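\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cut}{cut}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Def}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Reentrance in the random-plaquette gauge model]{On reentrance in the three-dimensional random-plaquette gauge model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on the three-dimensional $\pm J$ random-plaquette gauge model: (1) Wilson loops at zero temperature are bounded in terms of Wilson loops on the Nishimori line at strictly larger disorder; (2) for the toric code with faulty measurements, the threshold of minimum-weight decoding, with ties broken uniformly, is strictly below the optimal threshold. Wang, Harrington and Preskill left open whether these two thresholds coincide. The proof finds a local pattern of monopoles whose interior is invisible to ground states, and shows by a unique continuation argument that hiding this interior costs more information than a small increase of the noise.
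\end{abstract}

\maketitle

\section{Introduction}
We study the $\pm J$ random-plaquette $\Z_2$ gauge model in three dimensions, in the dual description used for decoding \cite{DKLP,WHP}. Let $\T=(\Z+\frac12)^3/L\Z^3$ and let $E$ be its set of nearest-neighbour edges. Half-integer coordinates allow us to centre cubes of even side at integer points. Sets are added modulo $2$. A \emph{chain} is a set $z\subset E$, and $\partial z$ is the set of vertices of odd degree in $z$.

Fix $p\in(0,\frac12)$ and put $w=p/(1-p)$. Let the random chain $z$ contain each edge independently with probability $p$, and call $T=\partial z$ its \emph{syndrome}. In the gauge model, $z$ is dual to the set of plaquettes with negative coupling and $T$ is the set of monopoles. A \emph{state} is a chain $z'$ with $\partial z'=T$. It is dual to the set of unsatisfied plaquettes and has Gibbs weight $e^{-2\beta|z'|}$. We allow all homology classes, so periodic and twisted boundary conditions are treated together.

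Two temperatures are special. On the \emph{Nishimori line} $e^{-2\beta}=w$, the Gibbs measure is the conditional law of $z$ given $T$. At $\beta=\infty$, it is uniform on the set $\M(T)$ of states of minimum cardinality.

A set $\Sigma\subset E$ is dual to a surface. The boundary of this surface is dual to the set $\gamma(\Sigma)$ of unit squares having an odd number of edges in $\Sigma$. Put $f_\Sigma(z)=(-1)^{|z\cap\Sigma|}$. The Wilson loop around $\Sigma$ is $f_\Sigma(z+z')$.

\begin{Def}
The averaged Wilson loops on the Nishimori line and at zero temperature are
$$W_N(p,\Sigma)=\E\big[\E[f_\Sigma(z)\mid T]^2\big],\qquad W_0(p,\Sigma)=\E[f_\Sigma(z)\varphi_\Sigma(T)],$$
where $\varphi_\Sigma(T)$ is the mean of $f_\Sigma$ over $\M(T)$.
\end{Def}

\subsection{Wilson loops at zero temperature}
The Cauchy--Schwarz inequality gives $W_0(p,\Sigma)^2\le W_N(p,\Sigma)$, which is a form of Nishimori's bound \cite{N81}. Our first result allows more disorder on the right-hand side.

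\begin{thm}\label{thm:wilson}
For every compact interval $I\subset(0,\frac12)$ there exists $\varepsilon\in(0,\frac12-\max I)$ such that, for all $p\in I$, $L\ge1500^2$ and $\Sigma\subset E$,
$$W_0(p,\Sigma)^2\le e^{|\gamma(\Sigma)|}\,W_N(p+\varepsilon,\Sigma).$$
\end{thm}

\begin{remark}
The factor $e^{|\gamma(\Sigma)|}$ is a perimeter term. Hence an area law on the Nishimori line at $p+\varepsilon$ implies an area law at zero temperature at $p$. Likewise, a perimeter law at zero temperature at $p$ implies one on the Nishimori line at $p+\varepsilon$.
\end{remark}

\subsection{Decoding thresholds}
Read the third coordinate as a periodic time. Then $z$ is the error history of a toric code: horizontal edges are qubit errors and vertical edges are measurement errors, both occurring at rate $p$. Let $\Sigma_i$ be the set of edges crossing the plane $x_i=0$. The \emph{class} of $z$ is $(f_{\Sigma_i}(z))_{i=1}^3$, and a decoder has to guess it from $T$. The optimal decoder returns a most likely class. The minimum-weight, or matching, decoder returns the class of a uniformly chosen element of $\M(T)$.

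Let $p_c$ be the supremum of those $p<\frac12$ for which the failure probability of the optimal decoder tends to $0$ as $L\to\infty$. Define $p_0$ in the same way for the minimum-weight decoder.

\begin{thm}\label{thm:threshold}
We have $p_0<p_c$. For every $p\in(p_0,p_c)$, the failure probability of the optimal decoder tends to $0$, while that of the minimum-weight decoder does not.
\end{thm}

\begin{remark}
Both theorems hold, with the same proofs, if we choose the lexicographically first element of $\M(T)$ for a fixed order on $E$. We do not cover arbitrary tie-breaking rules, some of which consult the optimal decoder.
\end{remark}

\begin{remark}
The gap given by the proof is far smaller than the one seen in simulations. The proof uses that the two error rates are equal, and it does not address positive temperatures off the Nishimori line.
\end{remark}

\subsection{Background and related work}
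\subsubsection{Vertical or reentrant boundary}
Nishimori \cite{N86} and Kitatani \cite{Kit} argued that the ferromagnetic boundary of the $\pm J$ Ising model is vertical below the Nishimori line. Dennis, Kitaev, Landahl and Preskill \cite{DKLP} identified the threshold of the toric code under faulty measurements with the Nishimori point of the gauge model. Wang, Harrington and Preskill \cite{WHP} noted that the arguments for verticality predict $p_0=p_c$ here too. They showed that the boundary is either vertical or reentrant, and left the alternative open. Their simulations gave $p_0=0.0293\pm0.0002$, and Ohno, Arakawa, Ichinose and Matsui \cite{OAIM} later estimated $p_c\approx0.033$. Thus the strict inequality is expected on numerical grounds. The only earlier rigorous comparison that we know for the gauge model is $p_0\le p_c$.

\subsubsection{Strict inequalities by local modification}
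We compare two derivatives of one function, as in the enhancement argument of Aizenman and Grimmett \cite{AG}. The idea of implanting a bounded pattern that constrains every optimizer comes from van den Berg and Kesten \cite{BK}. Squared conditional expectations were used to compare noise models on graphs by Abbe and Boix-Adser\`a \cite{AB} and by Polyanskiy and Wu \cite{PW}.

In percolation, the local step consists of deleting edges and rerouting paths. This is unavailable here, since no value of the syndrome deletes an edge. We propagate an approximate identity from vertex to vertex instead. One propagation rule, Lemma~\ref{lem:one}, is a version of zero forcing \cite{AIM,BG}. It cannot pass the edges or corners of a cube, so we add a second, nonlinear rule, Lemma~\ref{lem:grow}, which is specific to three dimensions. The iteration in Section~\ref{sec:shield} is a discrete form of Widman's hole-filling technique \cite{Wid}.

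\subsection{Notation}
\begin{itemize}
\item Throughout, $p$ lies in $I'=[\min I,\frac12(\max I+\frac12)]$. The positive constants $c$, $C$ and those implicit in $O(\cdot)$ depend only on $I$.
\item For an integer $r\ge1$, let $B_r=\{x\in(\Z+\frac12)^3:|x|_\infty<r\}$ and $S_r=B_r\setminus B_{r-1}$, with $B_0=\emptyset$. The standard basis is $\mathbf e_1,\mathbf e_2,\mathbf e_3$.
\item For a vertex set $U$, we write $E(U)$ for the edges with both endpoints in $U$, $\cut(U)$ for those with exactly one, and $\ev(U)$ for the group of subsets of $U$ of even cardinality. Note that
\begin{equation}\label{eq:cut}
|z\cap\cut(U)|\equiv|\partial z\cap U|\pmod 2.
\end{equation}
\item For a function $g$ on vertex sets, $\tau_Qg(X)=g(X+Q)$. An edge is identified with its pair of endpoints.
\end{itemize}

\section{Proof of Theorem~\ref{thm:wilson}}
\begin{Def}
A vertex set $T$ is \emph{shielded} if $|T\cap B_{130}|$ is even and
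$$T\cap(B_{253}\setminus B_{130})=\bigcup_{j=0}^{61}S_{131+2j}.$$
We call $B_{130}$ the \emph{core}. For an integer point $y$, we say that $T$ is shielded at $y$ if its translate by $-y$ is shielded.
\end{Def}

The proof rests on two deterministic lemmas. The first says that a shield separates ground states into two independent parts.

\begin{lem}\label{lem:shield}
If a syndrome $T$ is shielded, then no chain in $\M(T)$ has an edge meeting $S_{192}$.
\end{lem}

The second says that there is no such separation on the Nishimori line. Let $\Lambda=B_{1000}$. A \emph{boundary condition} is a pair $(\zeta,\psi)$ of real functions on subsets of $\Lambda$ such that $|\psi|\le\zeta$, $\max\zeta=1$, and the sets $X$ with $\zeta(X)>0$ are subsets of $S_{1000}$ whose cardinalities have a common parity. Let $\cX$ be the family of all subsets of $\Lambda$ with that parity. For $F\subset E(\Lambda)$ and $X\in\cX$, put
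$$Z^F(X)=\sum_{z\subset E(\Lambda)\setminus F}w^{|z|}\zeta(X+\partial z),\qquad A^F(X)=\sum_{z\subset E(\Lambda)\setminus F}w^{|z|}\psi(X+\partial z).$$
Write $Z=Z^\emptyset$, $A=A^\emptyset$ and $M=A/Z$. Since $\Lambda$ is a fixed connected graph,
\begin{equation}\label{eq:bounds}
Z\ge c\quad\text{and}\quad|A^F|\le Z^F\le C\qquad\text{on }\cX.
\end{equation}
Define
\begin{equation}\label{eq:delta}
\delta=\max\{|M(X)-M(X')|:\ X,X'\in\cX\text{ are shielded},\ X+X'\subset B_{130}\}.
\end{equation}

\begin{lem}\label{lem:local}
For every boundary condition and all $X,X'\in\cX$ with $X+X'\subset B_{996}$,
$$|M(X)-M(X')|\le C\delta.$$
\end{lem}

These lemmas are proved in Sections~\ref{sec:shield} and~\ref{sec:local}. We now deduce the theorem from them.

\medskip
\noindent\emph{Step 1: boxes.} As $L\ge1500^2$, there is a subset of $\Z/L\Z$ whose consecutive gaps are all $1500$ or $1501$. A \emph{centre} is a point $y$ with all three coordinates in this subset. Put $\Lambda_y=y+\Lambda$. Every edge lies in some $y+B_{996}$, and $\Lambda_y$ is disjoint from $y'+B_{253}$ for every other centre $y'$.

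Let $n=|\gamma(\Sigma)|$. Call $y$ \emph{clean} if $\Lambda_y$ contains no square of $\gamma(\Sigma)$. At most $8n$ centres are not clean. If $y$ is clean, then every cycle in $\Lambda_y$ meets $\Sigma$ an even number of times. Hence there is $U_y\subset\Lambda_y$ such that
\begin{equation}\label{eq:gauge}
(\Sigma+\cut(U_y))\cap E(\Lambda_y)=\emptyset.
\end{equation}

By \eqref{eq:cut}, adding a cut to $\Sigma$ changes none of $W_0$, $W_N$ and $\gamma(\Sigma)$. We add $\cut(U_y\cap(y+B_{253}))$ for every clean $y$. After this, $\Sigma$ has no edge inside $y+B_{253}$ for any clean $y$. Choose the sets $U_y$ anew for this $\Sigma$. Each contains all or none of $y+B_{253}$. Passing to its complement in $\Lambda_y$ if necessary, we assume that it contains none. Write $f=f_\Sigma$.

\medskip
\noindent\emph{Step 2: hiding cores.} Attach a mark $\xi_y\in\{0,1\}$ to every clean centre. Let $Y=Y_\xi(z)$ be obtained from $T$ by deleting $T\cap(y+B_{130})$ whenever $\xi_y=1$ and $T$ is shielded at $y$. Put
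$$G_\xi(p)=\E\big[\E[f(z)\mid Y]^2\big].$$
Let $G(p,s)$ be the mean of $G_\xi(p)$ when the marks are independent Bernoulli variables with parameter $s$. Clearly $G(p,0)=W_N(p,\Sigma)$.

Suppose that $T$ is shielded at a clean centre $y$. By Lemma~\ref{lem:shield}, $\M(T)$ is the product of the sets of minimizers of two problems, one inside $y+B_{191}$ and one outside $y+B_{192}$. The function $f$ depends only on the outer factor, and this factor does not depend on the syndrome in the core. Emptying the cores one at a time, we see that $\varphi_\Sigma(T)$ is a function of $Y$ when all marks equal $1$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
W_0(p,\Sigma)^2\le G(p,1).
\end{equation}

\medskip
\noindent\emph{Step 3: the derivative in $s$.} Fix $\xi$ and a clean centre $y$. Let $\tilde f=f_{\Sigma+\cut(U_y)}$. By \eqref{eq:cut}, $\tilde f(z)=(-1)^{|T\cap U_y|}f(z)$. This sign is a function of $Y$, because $U_y$ meets no core. Thus we may replace $f$ by $\tilde f$ in the definition of $G_\xi$.

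Let $z^{\rm out}=z\setminus E(\Lambda_y)$ and $Y^{\rm out}=Y\setminus\Lambda_y$. Both $Y^{\rm out}$ and, by \eqref{eq:gauge}, $\tilde f(z)$ are functions of $z^{\rm out}$, and $Y^{\rm out}$ does not depend on $\xi_y$. For each possible value $o$ of $Y^{\rm out}$, set
$$H_X=\{Y^{\rm out}=o,\ \partial z^{\rm out}\cap\Lambda_y=X\},\qquad \zeta(X)=\P(H_X),\qquad\psi(X)=\E[\tilde f(z);H_X].$$
If $\zeta(X)>0$, then $X\subset y+S_{1000}$. Also $|X|\equiv|o|\pmod 2$, since $|\partial z^{\rm out}|$ is even and all deleted sets are even. After translation and normalization, $(\zeta,\psi)$ is therefore a boundary condition.

Given $Y^{\rm out}=o$, the law of $T\cap\Lambda_y$ is proportional to $Z$, and
$$\E[\tilde f(z)\mid Y^{\rm out}=o,\ T\cap\Lambda_y=X]=M(X).$$
Write $M_y=\E[\tilde f(z)\mid Y^{\rm out},T\cap\Lambda_y]$. Let $\delta_y$ be the quantity \eqref{eq:delta}, regarded as a function of $Y^{\rm out}$.

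When $\xi_y=0$, observing $Y$ is the same as observing $(Y^{\rm out},T\cap\Lambda_y)$. Switching $\xi_y$ to $1$ lowers $G_\xi$ by the mean conditional variance of $M_y$ given the new observation. Two sets attaining the maximum in \eqref{eq:delta} give the same new observation, and by \eqref{eq:bounds} each has probability at least $c$ given $Y^{\rm out}$. The decrease is thus at least $c\,\E[\delta_y^2]$. Averaging also over the marks, we obtain
\begin{equation}\label{eq:ds}
-\partial_sG\ge c\sum_{y\text{ clean}}\E[\delta_y^2].
\end{equation}

\medskip
\noindent\emph{Step 4: the derivative in $p$.} Give each edge its own parameter $p_e$. Let $\partial_e$ be the derivative in $p_e$ at the point where all parameters equal $p$. Put $m(z)=\E[f(z)\mid Y]$ and $h=2fm-m^2$. The value $G_\xi$ is the maximum of $\E[2fg(Y)-g(Y)^2]$ over functions $g$, and it is attained at $m$. We may therefore keep $m$ fixed when differentiating, which gives
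\begin{equation}\label{eq:russo}
(1-2p)\,\partial_eG_\xi=\E[h(z+\{e\})-h(z)].
\end{equation}

Suppose first that $e\in E(y+B_{996})$ for a clean $y$. Let $\tilde m(z)=\E[\tilde f(z)\mid Y]$ and $\tilde m^e(z)=\tilde m(z+\{e\})$. Then $h=2\tilde f\tilde m-\tilde m^2$, and flipping $e$ changes neither $\tilde f$ nor $Y^{\rm out}$. Both $\tilde m$ and $\tilde m^e$ are functions of $(Y^{\rm out},T\cap\Lambda_y)$. Conditioning on this pair, the right-hand side of \eqref{eq:russo} becomes
$$\E\big[(M_y-\tilde m)^2-(M_y-\tilde m^e)^2\big].$$
For either value of $\xi_y$, $\tilde m^e$ is an average of values of $M$ at sets that differ from $T\cap\Lambda_y$ only in $y+B_{996}$. Lemma~\ref{lem:local} gives $|M_y-\tilde m^e|\le C\delta_y$, so $-\partial_eG_\xi\le C\,\E[\delta_y^2]$.

At most $Cn$ edges remain. Such an edge $e$ meets no box $y+B_{253}$ with $y$ clean, so flipping it changes $Y$ to $Y+e$. Hence $m^e(z)=m(z+\{e\})$ is a function of $Y$, and$$\E[h(z+\{e\})]=\E[\pm2mm^e-(m^e)^2].$$
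We have $\E[h]=\E[m^2]=G_\xi$ and $\E[(m^e)^2]\le G_\xi/w$. Thus $-\partial_eG_\xi\le CG_\xi$.

Summing over edges, averaging over marks and using \eqref{eq:ds}, we find a constant $C_1$ such that
\begin{equation}\label{eq:AG}
-\partial_pG\le C_1(-\partial_sG+nG)\qquad\text{on }I'\times[0,1].
\end{equation}

\medskip
\noindent\emph{Step 5: integration.} Choose $0<\varepsilon\le1/C_1$ with $\max I+\varepsilon\in I'$. For $p\in I$ and $t\in[0,1]$, \eqref{eq:ds} and \eqref{eq:AG} give
$$\frac{d}{dt}G(p+\varepsilon t,1-t)=\varepsilon\,\partial_pG-\partial_sG\ge-nG.$$
Therefore $G(p,1)\le e^nG(p+\varepsilon,0)$, and \eqref{eq:CS} completes the proof. \qed

\section{Proof of Lemma~\ref{lem:shield}}\label{sec:shield}
We first show that any even set on the surface of a cube can be paired up at a cost of at most half the size of the surface.

\begin{lem}\label{lem:ham}
Every $Q\in\ev(S_r)$ is the boundary of a chain in $E(S_r)$ with at most $|S_r|/2$ edges.
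\end{lem}

\begin{proof}
Each horizontal layer of $S_r$ is a cycle or a $2r\times2r$ grid, so it has a Hamiltonian cycle. That cycle contains both horizontal edges at the corner $x_1=x_2=r-\frac12$. Merge the cycles of two consecutive layers by replacing a parallel pair of these edges with the two vertical edges between their endpoints. Using the two horizontal directions alternately, we can merge all layers and obtain a Hamiltonian cycle of $S_r$. The set $Q$ is the boundary of two complementary sets of edges of this cycle, and we take the smaller one.
\end{proof}

Let $T$ be shielded and $z\in\M(T)$. Call $S_{131+2j}$, $0\le j\le61$, the \emph{full} shells, and $S_{132+2j}$, $0\le j\le60$, the \emph{empty} shells. Let $k_j$ be the number of edges of $z$ meeting $S_{132+2j}$. No edge meets two empty shells. For $0\le i\le30$, put
$$H_i=\sum_{|j-30|\le i}k_j.$$
We claim that $H_{i+1}\ge2H_i$ for $i\le29$.

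Let $U$ be the union of the shells $S_r$ with $|r-192|\le2i+1$. Its innermost and outermost shells are full. Put $z_U=z\cap E(U)$, and let $\sigma$ be the total size of the full shells in $U$. The number $k=|z\cap\cut(U)|$ satisfies
$$k\le k_{29-i}+k_{31+i}=H_{i+1}-H_i.$$
Every vertex of a full shell meets an edge of $z$. An edge counted by $H_i$ or by $k$ covers at most one such vertex in $U$, and any other edge of $z_U$ covers two. Hence
\begin{equation}\label{eq:cover}
\sigma\le2(|z_U|-H_i)+H_i+k.
\end{equation}

The set $\partial z_U$ lies in the full shells of $U$, and it meets each of them in an even set. Indeed, all shells have even size, and $\partial z_U$ contains every full shell of $U$ other than the two extreme ones. If $S_r$ is the innermost shell, then $|T\cap B_{r-1}|$ is even. By \eqref{eq:cut}, an even number of edges of $z$ join $B_{r-1}$ to $S_r$, so $|\partial z_U\cap S_r|$ is even. The outermost shell follows because $|\partial z_U|$ is even.

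By Lemma~\ref{lem:ham}, some chain in $E(U)$ with boundary $\partial z_U$ has at most $\sigma/2$ edges. Minimality of $z$ gives $2|z_U|\le\sigma$. Together with \eqref{eq:cover}, this yields $H_i\le k$ and proves the claim. Finally,
$$2^{30}k_{30}\le H_{30}\le|E(B_{253})|\le3\cdot506^3<2^{30}.$$
Thus $k_{30}=0$, as required. \qed

\section{Proof of Lemma~\ref{lem:local}}\label{sec:local}
Fix a boundary condition. For $X\in\cX$ and $U\subset\Lambda$, let
$$\osc_X(U)=\max_{Q\in\ev(U)}|M(X+Q)-M(X)|.$$
For an edge $e\notin F$ we have $Z^F=(1+w\tau_e)Z^{F\cup\{e\}}$, and likewise for $A$. Moreover,
$$(1+w\tau_e)^{-1}=\frac{1-w\tau_e}{1-w^2}.$$
If $e\in E(U)$, these operators act on functions on the coset $X+\ev(U)$. Together with \eqref{eq:bounds}, this shows that for every $F\subset E(U)$,
\begin{equation}\label{eq:delete}
c\osc_X(U)\le\max_{X+\ev(U)}\big|A^F-M(X)Z^F\big|\le C\osc_X(U).
\end{equation}
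We now give two ways to enlarge a set on which $M$ oscillates little.

\begin{lem}\label{lem:one}
Suppose that $u\in U\cap B_{999}$ has exactly one neighbour $v$ outside $U$. Then $\osc_X(U\cup\{v\})\le C\osc_X(U)$ for every $X\in\cX$.
\end{lem}

\begin{proof}
Write $N^F=A^F-M(X)Z^F$ and $\eta=\osc_X(U)$. Let $F_1$ be the set of edges at $u$, and let $F_0$ be $F_1$ without the edge $\{u,v\}$. By \eqref{eq:delete}, $N^{F_0}=O(\eta)$ on $X+\ev(U)$.

Take $X'\in X+\ev(U\cup\{v\})$. Since $u\notin S_{1000}$, the function $N^{F_1}$ vanishes on sets containing $u$. If $u\notin X'$, it follows that
$$N^{F_0}(X')=N^{F_1}(X'),\qquad N^{F_0}(X'+\{u,v\})=wN^{F_1}(X').$$
One of $X'$ and $X'+\{u,v\}$ belongs to $X+\ev(U)$. So $N^{F_1}(X')=O(\eta)$ in all cases. Now apply \eqref{eq:delete} to $U\cup\{v\}$ and $F_1$.
\end{proof}

The second rule needs a fact about averages over the subsets of a three-element set.

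\begin{lem}\label{lem:star}
Let $m$ and $\rho$ be real functions on the subsets of a three-element set. Suppose that $\rho$ sums to $1$ over the even subsets and to $1$ over the odd subsets, and that $c_0\le\rho\le\frac12-c_0$ for some $c_0>0$. For $q\in\{0,1\}$, put
$$m_q(t)=\frac{\sum_{s:\,|s+t|\equiv q}w^{|s+t|}\rho(s)m(s)}{\sum_{s:\,|s+t|\equiv q}w^{|s+t|}\rho(s)},$$
where the congruences are modulo $2$. If $|m_0(t)-m_1(t)|\le\eta$ for all $t$, then $\max m-\min m\le C\eta$. Here constants may also depend on $c_0$.
\end{lem}

\begin{proof}
Let $\kappa=1-w^2$, let $\bar t$ be the complement of $t$, and let $\mu(t)$ be the $\rho$-mean of $m$ over the parity class of $t$. Set
$$x(t)=\kappa\rho(t)(m(t)-\mu(t)),\qquad g(t)=\frac1{w^2+\kappa\rho(t)},\qquad h(t)=\frac1{1-\kappa\rho(t)}.$$
Three of the four powers of $w$ in each average coincide. This gives
$$m_0(t)=\mu(t)+g(t)x(t),\qquad m_1(t)=\mu(\bar t)-h(\bar t)x(\bar t).$$
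Let $\Delta$ be the odd mean minus the even mean. For even $t$, the hypothesis at $t$ and at $\bar t$ reads
\begin{align*}
g(t)x(t)+h(\bar t)x(\bar t)&=\Delta+O(\eta),\\
h(t)x(t)+g(\bar t)x(\bar t)&=-\Delta+O(\eta).
\end{align*}
Since $1/h-1/g=\kappa(1-2\rho)\ge2\kappa c_0$, the determinant $d(t)=g(t)g(\bar t)-h(t)h(\bar t)$ lies in $[c,C]$. Therefore
$$x(t)=\frac{g(\bar t)+h(\bar t)}{d(t)}\,\Delta+O(\eta).$$
The coefficient of $\Delta$ is at least $c$, while the sum of $x(t)$ over even $t$ is zero. Hence $\Delta=O(\eta)$. The system then gives $x=O(\eta)$ everywhere, and the conclusion follows from $\rho\ge c_0$.
\end{proof}

For $r=1,2$, let $D_r=\{x\in(\Z+\frac12)^3:|x|_1\le r+\frac32\}$. The next lemma passes from $D_1$ to $D_2$. In contrast with Lemma~\ref{lem:one}, its hypothesis is needed for all values of the syndrome on the added vertices.

\begin{lem}\label{lem:grow}
Let $y\in\Z^3$ satisfy $y+D_2\subset B_{999}$, and let $X_0\in\cX$. If $\osc_X(y+D_1)\le\eta$ for every $X\in X_0+\ev(y+D_2)$, then $\osc_{X_0}(y+D_2)\le C\eta$.
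\end{lem}

\begin{proof}
We use coordinates centred at $y$ and write $\cT=X_0+\ev(D_2)$. Put
$$o=(\tfrac12,\tfrac12,\tfrac12),\qquad u_i=o+\mathbf e_i,\qquad v_{ij}=o+\mathbf e_i+\mathbf e_j,\qquad V_i=\{v_{i1},v_{i2},v_{i3}\}.$$
Each $u_i$ has three neighbours in $D_1$, and its other neighbours form $V_i$. The set $V=V_1\cup V_2\cup V_3$ is the part of $D_2\setminus D_1$ in the positive octant. It suffices to prove
\begin{equation}\label{eq:goal}
M(X+\{o,v\})-M(X)=O(\eta)\qquad(X\in\cT,\ v\in V).
\end{equation}
Indeed, the same argument applies in the other octants, and the resulting pairs together with $\ev(D_1)$ generate $\ev(D_2)$.

\medskip
\noindent\emph{Step 1: three stars.} Let $F_1$ be the set of all edges at $u_1,u_2,u_3$, and let $F_0=F_1\cap E(D_1)$. Write $A'=A^{F_1}$ and $Z'=Z^{F_1}$. Let $\cY$ consist of the sets in $\cT$ that contain none of the $u_i$. The graph $\Lambda\setminus\{u_1,u_2,u_3\}$ is connected, so $c\le Z'\le C$ on $\cY$.

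For $S\subset V$, let $\theta_S=\prod_{v\in S}\tau_{\{o,v\}}$. These commuting shifts act on functions on $\cY$. Define
$$J_i^q=\sum_{S\subset V_i,\ |S|\equiv q}w^{|S|}\theta_S\quad(q=0,1),\qquad K_i=\sum_{S\in\ev(V_i)}\theta_S.$$
With $a_0=(1-w^2)/w^2$ and $a_1=-(1-w^2)$, we have
\begin{equation}\label{eq:J}
J_i^0=w^2(K_i+a_0),\qquad J_i^1=w\,\theta_{V_i}(K_i+a_1),\qquad a_0+a_1=-a_0a_1>0.
\end{equation}
For $X\in\cY$ and $q\in\{0,1\}^3$, summing over the edges from $u_i$ to $V_i$ gives
$$Z^{F_0}\Big(X+\sum_iq_i\{o,u_i\}\Big)=J_1^{q_1}J_2^{q_2}J_3^{q_3}Z'(X),$$
and the same holds for $A$. By \eqref{eq:delete} and the hypothesis,
\begin{equation}\label{eq:stars}
J_1^{q_1}J_2^{q_2}J_3^{q_3}A'(X)=M(X)\,J_1^{q_1}J_2^{q_2}J_3^{q_3}Z'(X)+O(\eta).
\end{equation}

\medskip
\noindent\emph{Step 2: varying the strength of two stars.} For linear combinations $R,R'$ of the shifts $\theta_S$, define a function on $\cY$ by
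$$\Phi(R,R')=(J_1^0RA')(J_1^1R'Z')-(J_1^1RA')(J_1^0R'Z').$$
It is bilinear in $(R,R')$ and satisfies $\theta_S\Phi(R,R')=\Phi(\theta_SR,\theta_SR')$. By \eqref{eq:stars}, $\Phi(R,R)=O(\eta)$ for $R=J_2^{q_2}J_3^{q_3}$. Put $R_{a,b}=(K_2+a)(K_3+b)$. Removing the scalars and shifts in \eqref{eq:J}, we get
\begin{equation}\label{eq:Phi}
\Phi(R_{a,b},R_{a,b})=O(\eta)\qquad\text{on }\cY
\end{equation}
for $a,b\in\{a_0,a_1\}$. We claim that \eqref{eq:Phi} holds for all $a,b\in[0,1]$.

Fix $b\in\{a_0,a_1\}$ and let $R=K_3+b$. The left-hand side of \eqref{eq:Phi} equals $\Phi_0+a\Phi_1+a^2\Phi_2$, where
$$\Phi_0=\Phi(K_2R,K_2R),\quad\Phi_1=\Phi(K_2R,R)+\Phi(R,K_2R),\quad\Phi_2=\Phi(R,R).$$
Eliminating $\Phi_2$ between the estimates at $a_0$ and $a_1$ gives
$$(a_0+a_1)\Phi_0+a_0a_1\Phi_1=O(\eta).$$
By \eqref{eq:J}, this means $\Phi_0-\Phi_1=O(\eta)$. On the other hand, $\theta_SK_2=K_2$ for the four sets $S\in\ev(V_2)$. Hence
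$$K_2\Phi_0=4\Phi_0,\qquad K_2\Phi_1=2\Phi_0.$$
It follows that $2\Phi_0=K_2(\Phi_0-\Phi_1)=O(\eta)$, and then $\Phi_1$ and $\Phi_2$ are $O(\eta)$ as well. This proves \eqref{eq:Phi} for $a\in[0,1]$ and $b\in\{a_0,a_1\}$. The same argument in the variable $b$, with $a\in[0,1]$ fixed, proves the claim.

\medskip
\noindent\emph{Step 3: the remaining star.} Fix $X\in\cY$ and $a,b\in[0,1]$. For $t\subset V_1$, let
$$\lambda(t)=\theta_tR_{a,b}Z'(X),\qquad m(t)=\theta_tR_{a,b}A'(X)/\lambda(t).$$
We have $c\le\lambda\le C$. Let $\rho$ be $\lambda$ normalized within each parity class. Evaluating \eqref{eq:Phi} at the eight shifts of $X$ and dividing by the denominators, we obtain $m_0(t)-m_1(t)=O(\eta)$ in the notation of Lemma~\ref{lem:star}.

The operator $R_{0,0}=K_2K_3$ is unchanged by $\theta_{\{v_{12},v_{23}\}}$ and by $\theta_{\{v_{23},v_{13}\}}$. It is therefore unchanged by their product $\theta_{\{v_{12},v_{13}\}}$, and $\{v_{12},v_{13}\}\in\ev(V_1)$. So for $a=b=0$, the four values of $\rho$ in each parity class form two equal pairs. As $\rho\ge c$, this gives $\rho\le\frac12-c$. Changing $(0,0)$ to $(a,b)$ changes $\rho$ by $O(a+b)$. Hence Lemma~\ref{lem:star} applies uniformly for $a,b\in[0,c_1]$, where $c_1>0$ depends only on $I$.

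For $v\in V_1$ and $X'=X+\{o,v\}$, we conclude that
$$R_{a,b}A'(X')\,R_{a,b}Z'(X)-R_{a,b}A'(X)\,R_{a,b}Z'(X')=O(\eta)\qquad(a,b\in[0,c_1]).$$
The left-hand side is a polynomial of degree at most two in each of $a$ and $b$. By interpolation, its coefficients are $O(\eta)$. The coefficient of $a^2b^2$ is $A'(X')Z'(X)-A'(X)Z'(X')$. Thus $M'=A'/Z'$ satisfies
\begin{equation}\label{eq:Mprime}
M'(X+\{o,v\})-M'(X)=O(\eta)\qquad(X\in\cY)
\end{equation}
for $v\in V_1$. Permuting the three stars gives the same for all $v\in V$.

\medskip
\noindent\emph{Step 4: restoring the edges.} Take $q=(0,0,0)$ in \eqref{eq:stars}. Up to $O(\eta)$, it expresses $M(X)$ as a weighted average of the values $\theta_SM'(X)$. By \eqref{eq:Mprime}, $M=M'+O(\eta)$ on $\cY$. This proves \eqref{eq:goal} for $X\in\cY$. Every set in $\cT$ differs from a set in $\cY$ by an element of $\ev(D_1)$, so the hypothesis extends \eqref{eq:goal} to all of $\cT$.
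\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $\cS$ be the family of shielded sets in $\cX$. Call $U$ \emph{neutral} if $\osc_X(U)\le C\delta$ for all $X\in\cS$. We will apply Lemmas~\ref{lem:one} and~\ref{lem:grow} a bounded number of times, so the final constant depends only on $I$. The core is neutral by \eqref{eq:delta}.

We first cross the shield. For $0\le i\le128$, consider the square
$$Q_i=\{x:\ x_3=\tfrac{259}2+i,\ |x_1|<130-i,\ |x_2|<130-i\}.$$
The square $Q_0$ is the top face of the core. If $v\in Q_{i+1}$, then $u=v-\mathbf e_3$ lies in $Q_i$, and all neighbours of $u$ other than $v$ lie in $B_{130}\cup Q_0\cup\dots\cup Q_i$. By Lemma~\ref{lem:one}, the union of the core and all these squares is neutral. It contains $y_0+D_1$, where $y_0=(0,0,256)$.

Next we go around the shield. Let $y\in\Z^3$ satisfy $256\le|y|_\infty\le996$. Then $y+D_2\subset B_{999}\setminus B_{253}$, so $\cS$ is closed under adding elements of $\ev(y+D_2)$. By Lemma~\ref{lem:grow}, if $y+D_1$ is neutral, then so is $y+D_2$. The latter contains $y'+D_1$ for every neighbour $y'$ of $y$. The set of admissible $y$ is connected and contains $y_0$, so all the sets $y+D_1$ are neutral. Neighbouring ones overlap, and hence their even subsets generate the even subsets of their union. Adding these subsets preserves $\cS$, so the union is neutral. In particular, $B_{996}\setminus B_{256}$ is neutral.

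Finally, we add the vertices $v$ of $B_{256}$ one horizontal layer at a time, from the top down. Lemma~\ref{lem:one} applies each time with $u=v+\mathbf e_3$. Thus $B_{996}$ is neutral.

Every $X\in\cX$ agrees outside $B_{996}$ with some $X_0\in\cS$: insert the shield, empty the core, and correct the parity at one vertex of $B_{996}\setminus B_{253}$. If $X'\in\cX$ and $X+X'\subset B_{996}$, then $M(X)$ and $M(X')$ are both within $C\delta$ of $M(X_0)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:threshold}}
We first recall why both thresholds lie in $[\frac1{100},\frac14]$. The lower bound is the Peierls argument of \cite{DKLP}. If $z'\in\M(T)$ is in the wrong class, then $z+z'$ contains a non-contractible simple cycle. Its length $k$ is at least $L$, and by minimality at least half of its edges lie in $z$. The failure probability is therefore at most
$$L^3\sum_{k\ge L}6\cdot5^{k-1}\,2^kp^{k/2},$$
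which tends to $0$ for $p<\frac1{100}$.

For the upper bound, generate $z$ by selecting each edge with probability $2p$ and then keeping each selected edge with probability $\frac12$. Consider one horizontal two-dimensional torus. By duality, either its selected edges or the duals of its unselected edges contain a cycle that is non-trivial modulo $2$. For $p\ge\frac14$, the first alternative thus has probability at least $\frac12$. Given the selected set, adding such a cycle to $z$ preserves its law and its syndrome, but changes its class. Every decoder then fails with probability at least $\frac14$. Hence $\frac1{100}\le p_0\le p_c\le\frac14$.

Take $\varepsilon$ from Theorem~\ref{thm:wilson} for $I=[\frac1{200},\frac14]$. Choose $p\in I$ with $p>p_0-\varepsilon$ at which the failure probability of the minimum-weight decoder tends to $0$. Then $W_0(p,\Sigma_i)\to1$ for $i=1,2,3$. Since $\gamma(\Sigma_i)=\emptyset$, Theorem~\ref{thm:wilson} gives $W_N(p+\varepsilon,\Sigma_i)\to1$.

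At noise rate $p+\varepsilon$, guess $f_{\Sigma_i}(z)$ by the sign of its conditional expectation. This guess is wrong with probability
$$\tfrac12\,\E\big[1-|\E[f_{\Sigma_i}(z)\mid T]|\big]\le\tfrac12\big(1-W_N(p+\varepsilon,\Sigma_i)\big)\longrightarrow0.$$
A union bound over $i$ shows that $p_c\ge p+\varepsilon>p_0$.

The failure probability of the optimal decoder is non-decreasing in $p$, because a decoder can add known independent noise and subtract its class afterwards. It therefore tends to $0$ for every $p<p_c$, which proves the last assertion. \qed

\end{document}
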